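# Exponential mixing and relaxation enhancement by an unforced steady Euler flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a bounded smooth domain of Euclidean space $\mathbb R^3$ and a smooth steady solution of the incompressible Euler equations in it, with no force and no control, whose flow is exponentially mixing. At amplitude $a$, this solution relaxes every diffusive passive scalar at a rate at least of order $a/\log^2a$. Both properties survive small deformations of the domain, and they hold for irrotational flows as well as for Beltrami flows with nonzero vorticity. The domain is designed by means of a controllability theorem for planar potential flows with moving walls. The decay of correlations comes from a Dolgopyat-type estimate for flows that are hyperbolic in a metric which degenerates at the walls.

**Keywords.** Relaxation enhancement, exponential mixing, steady Euler flows, Lagrangian controllability, transfer operators

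**MSC2020.** 35Q31, 37A25, 37D25, 76F25, 93B05

## 1.1 Introduction

The aim of this paper is to find, among the steady solutions of the unforced Euler equations, a field that mixes and dissipates passive scalars almost as fast as any smooth field can. Let $\Omega\subset\mathbb R^3$ be a bounded connected domain with smooth boundary and outer normal $n$. We call a vector field *admissible* if it is smooth on $\overline\Omega$, divergence-free and tangent to $\partial\Omega$. For such a field $v$ and an amplitude $a>0$, consider
$$
\partial_t\phi_a+a\,v\cdot\nabla\phi_a-\Delta\phi_a=0,\qquad \partial_n\phi_a|_{\partial\Omega}=0,\qquad \phi_a(0)=f. \tag{1.1}
$$
The following notion is due to Constantin, Kiselev, Ryzhik and Zlatoš [CKRZ].

**Definition 1.1.** The field $v$ is *relaxation enhancing* if, for all $t,\delta>0$ and all sufficiently large $a$, one has $\|\phi_a(t)\|_{L^2}\le\delta\|f\|_{L^2}$ for every $f$ of zero mean.

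Koike, Nersesyan, Rissel and Tucsnak [KNRT] observed that the known fields of this kind generally do not solve the equations of fluid motion. They obtained enhanced relaxation for the Euler system on $\mathbb T^2$ driven by four scalar controls. With spatially localized controls, they obtained it for a projection of the scalar. Their control depends on $t$ and $\delta$, and no rate is given. Exponential mixing is known for the Navier–Stokes system under a persistent random force [BBP, CR]. It is also known for fields that are not required to solve a fluid equation, such as the Lipschitz time-periodic flow of [ELM] and the smooth autonomous flow on $\mathbb T^3$ of Jiang and Zhang [JZ].

Here we ask whether the force can be removed altogether, that is, whether $v$ can solve
$$
(v\cdot\nabla)v+\nabla p=0,\qquad \operatorname{div}v=0,\qquad v\cdot n|_{\partial\Omega}=0. \tag{1.2}
$$
There is little room for this, because a nonconstant smooth first integral rules out relaxation enhancement. In the plane, the stream function is such an integral. In three dimensions, the Bernoulli function $p+|v|^2/2$ must be constant, which leads to the eigenfields of the curl [Ar]. These cannot be perturbed locally.

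If the Riemannian metric may be chosen freely, contact Anosov flows are steady Euler flows [EG] and mix exponentially [Do, Li]. In Euclidean space, Beltrami fields are known to contain knotted invariant tori and universal dynamics [EP, BFP], but those results do not describe almost every trajectory. We know of no steady Euler flow in a Euclidean domain for which a rate of mixing, or of relaxation enhancement, has been established.

The precise results are Theorems 2.1 and 2.2 below. They have the following consequence.

**Corollary 1.2.** *There are a domain $\Omega\subset\mathbb R^3$ and a smooth solution of (1.2) which is exponentially mixing and relaxation enhancing.*

The paper is organized as follows. Section 2 states the main results. Section 3 proves a controllability theorem for planar potential flows, and Section 4 turns such flows into steady three-dimensional ones. Sections 5 and 6 establish exponential mixing for an open class of flows with boundary. Section 7 completes the proofs.

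## 2. Main results

The letters $C,c$ denote positive constants which may change from line to line, and $X\asymp Y$ means $cY\le X\le CY$. An admissible field with flow $\Phi_t$ is *exponentially mixing* if there are $C,\gamma>0$ such that
$$
\Big|\int_\Omega (f\circ\Phi_t)\,g\,dx\Big|\le Ce^{-\gamma t}\|f\|_{H^1}\|g\|_{H^1}\qquad(t\ge0) \tag{2.1}
$$
for all $f,g\in H^1(\Omega)$ with $\int g=0$. An admissible field with $\operatorname{curl}v=\lambda v$, $\lambda\in\mathbb R$, solves (1.2) with $p=-|v|^2/2$.

**Theorem 2.1.** *There exist a bounded connected smooth domain $\Omega\subset\mathbb R^3$ and a nowhere vanishing admissible field $v$ with $\operatorname{curl}v=0$ which is exponentially mixing. Moreover:*

1. *every admissible field on $\Omega$ sufficiently $C^2$-close to $v$ is exponentially mixing;*
2. *for every sufficiently small $\lambda\ne0$, the domain $\Omega$ carries an exponentially mixing admissible field with $\operatorname{curl}v_\lambda=\lambda v_\lambda$;*
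3. *every smooth domain sufficiently $C^4$-close to $\Omega$ carries an exponentially mixing irrotational admissible field.*

**Theorem 2.2.** *For each of these fields there is $c>0$ such that, for all $a\ge2$, $t\ge0$ and $f\in L^2(\Omega)$ of zero mean,*
$$
\|\phi_a(t)\|_{L^2}\le e^{\pi/2}\exp\Big(-\frac{c\,a\,t}{\log^2a}\Big)\|f\|_{L^2}.
$$

**Remark 2.3.** The irrotational fields satisfy $\Delta v=0$. They are therefore also unforced steady solutions of the Navier–Stokes equations, for every viscosity, with the slip conditions $v\cdot n=0$ and $\operatorname{curl}v\times n=0$.

**Remark 2.4.** A Lipschitz field needs a time at least of order $(\log a)/a$ to halve the norm of every solution of (1.1); see, e.g., [MD]. Theorem 2.2 is thus optimal up to one logarithm, which we do not remove. The domain is a long solid torus with three braided tubes taken out. The method says nothing about the flat torus $\mathbb T^3$.

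We now describe the proofs. As in [KNRT], controllability is the source of the flow, but the control is the shape of the container and is fixed once and for all. Moving the walls of a planar region produces a potential flow, and we show that such flows approximate any area-preserving map fixing each boundary circle as a set. Turning time into the angle around a very large circle gives a steady flow in $\mathbb R^3$ with almost the same return map.

Since the return map is prescribed only approximately, the target must be robustly hyperbolic. We use a toral automorphism blown up at four points, whose $C^2$-robust transitivity was proved by Arroyo and Pujals [AP]. The theorems of Tsujii and Zhang [Ts, TZ] on three-dimensional Anosov flows do not apply to it. After blowing down, the perturbed map is only Lipschitz and its return time is discontinuous.

We therefore induce on a Cantor set of orbits that approach the walls slowly, in the spirit of Young [Yo]. We then run Dolgopyat's cancellation argument [Do] at a scale which depends on the orbit, an idea taken from [TZ]. Here the scale is given by a Birkhoff sum of a version of the longitudinal KAM cocycle of Foulon and Hasselblatt [FH].

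## 3. Controllability by moving the walls

Let $D\subset\mathbb R^2$ be a bounded connected smooth domain. A *stirring* of $D$ is a smooth family of embeddings $X_t:\overline D\to\mathbb R^2$, $t\in[0,2\pi]$, constant in $t$ near both endpoints, such that
$$
X_0=\mathrm{id},\qquad \partial_tX_t=\nabla\psi_0(t,X_t),\qquad \Delta\psi_0(t,\cdot)=0\ \text{ in } D_t:=X_t(D).
$$
We call $X_{2\pi}$ its *holonomy*, and say that the stirring is *closed* if $D_{2\pi}=D$. Stirrings can be reparametrized in time and concatenated.

Periodic potential stirring was studied by Boyland [Bo], and Lagrangian control by potential flows by Glass and Horsin [GH]. The bracket argument below is modelled on Andersén–Lempert theory [AL].

**Theorem 3.1.** *Let $G$ be an orientation- and area-preserving diffeomorphism of $\overline D$ mapping each boundary circle to itself. Then $G$ is a limit in $C^\infty(\overline D)$ of holonomies of closed stirrings.*

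*Proof.* *Step 1: Hamiltonian extension.* Extend $G$ over the components of the complement to a compactly supported diffeomorphism of $\mathbb R^2$. By Smale's theorem [Sm], it is the endpoint of a compactly supported isotopy $G_t$, $t\in[0,1]$, with $G_0=\mathrm{id}$.

Let $\lambda=y_1dy_2$. The form $G_1^*\lambda-\lambda$ is closed on $\overline D$ and has zero integral over each boundary circle. Hence it equals $dg$ on $\overline D$ for some $g\in C_c^\infty(\mathbb R^2)$. Put $\lambda_t=G_t^*\lambda-\lambda-t\,dg$.

Apply Moser's argument to the area forms $d\lambda+s\,d\lambda_t$, $s\in[0,1]$, with the primitive $\lambda_t$. It gives diffeomorphisms $K_t$, smooth in $t$, such that $G_t\circ K_t$ preserves area and $K_t$ fixes the zeros of $\lambda_t$. Thus $K_0=\mathrm{id}$, and $K_1=\mathrm{id}$ on $\overline D$. So $G$ is the restriction of the time-one map of a Hamiltonian $H_t$.

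*Step 2: brackets.* For complex polynomials $P,Q$ in $y=y_1+iy_2$, the Poisson bracket of their real parts is $\operatorname{Im}(P'\overline{Q'})$. These functions span all real polynomials on $\mathbb R^2$. After a $C^\infty$-approximation on a large disc, we may therefore assume that $H_t=\sum_jc_j(t)\{P_j,Q_j\}$, a finite sum with $P_j,Q_j$ real harmonic polynomials. The Hamiltonian fields of $P_j$ and $Q_j$ are gradients of harmonic polynomials, so their flows define stirrings.

Compose, over $j$, the group commutators of the time-$\sqrt\delta$ flows of $c_j(t)P_j$ and $Q_j$, taken in the appropriate order. The result is
$$
K_{t,\delta}=\mathrm{id}+\delta\,\nabla^\perp H_t+O(\delta^{3/2})
$$
in every $C^k$ norm on compact sets. This is a consistent one-step scheme for the flow of $H_t$, and so is its prolongation to $k$-jets. Hence $K_{1-\delta,\delta}\circ\dots\circ K_{0,\delta}$ converges in $C^\infty(\overline D)$ to the time-one map as $1/\delta\to\infty$ through the integers. We obtain holonomies $Y$ tending to $G$.

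*Step 3: closing the stirring.* The area-preserving embeddings $E=Y\circ G^{-1}$ tend to the inclusion of $\overline D$. Let $E_s=l(s)\big((1-s)E+s\,\mathrm{id}\big)$, where $l(s)>0$ is chosen so that $|E_s(D)|=|D|$. Then $E_0=E$ and $E_1=\mathrm{id}$.

The normal velocity of $\partial E_s(D)$ has zero integral, so it is the normal derivative of a harmonic function in $E_s(D)$. By Schauder estimates, the gradients of these functions tend to zero in every $C^k$ norm as $Y\to G$. They define a stirring from $Y(D)$ to $D$, which we append to the previous one. The resulting holonomies still tend to $G$. ∎

## 4. Harmonic fields in long tubes

Fix a closed stirring and let $\mathcal M=\{(t,y):t\in\mathbb R/2\pi\mathbb Z,\ y\in\overline{D_t}\}$. For small $\varepsilon>0$, let $\overline{\Omega_\varepsilon}$ be the image of $\mathcal M$ under
$$
(t,y)\mapsto\big((\varepsilon^{-1}+y_1)\cos t,\ (\varepsilon^{-1}+y_1)\sin t,\ y_2\big).
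$$
The Euclidean metric becomes $dy^2+\varepsilon^{-2}h^2dt^2$, with $h=1+\varepsilon y_1$. Harmonic fields in thin tubes of circular section were analysed in [EP].

**Proposition 4.1.** *For small $\varepsilon$, the domain $\Omega_\varepsilon$ carries an irrotational admissible field transverse to the sections $t=\mathrm{const}$. Its return map $F_\varepsilon$ and return time $\tau_\varepsilon$ on $\{t=0\}\simeq\overline D$ satisfy, in $C^2(\overline D)$ as $\varepsilon\to0$,*
$$
F_\varepsilon\to X_{2\pi},\qquad \frac{\tau_\varepsilon-2\pi}{\varepsilon}\to2\int_0^{2\pi}y_1\circ X_t\,dt .
$$

*Proof.* *Step 1: formal solution.* For smooth $g(t)$ and $\psi(t,y)$, periodic in $t$, the field
$$
V=\varepsilon^{-2}\nabla(t+g+\varepsilon^2\psi)=h^{-2}(1+g'+\varepsilon^2\partial_t\psi)\,\partial_t+\nabla_y\psi
$$
is irrotational. It is admissible exactly when $hV$ has the following property (P): it is divergence-free for $dt\,dy$ and tangent to $\partial\mathcal M$.

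Insert $g=\sum_{k\ge1}\varepsilon^kg_k$ and $\psi=\sum_{k\ge0}\varepsilon^k\psi_k$, where $\psi_0$ is the potential of the stirring. Then $hV=\sum\varepsilon^kJ_k$, and $J_0=\partial_t+\nabla_y\psi_0$ has property (P). For $k\ge1$,
$$
J_k=g_k'\,\partial_t+\nabla_y\psi_k+B_k,
$$
where $B_k$ depends only on earlier terms. Since $|D_t|$ is constant, we can choose a periodic $g_k$ for which $\int_{D_t}J_k^t\,dy$ is independent of $t$. If $\beta$ is the normal velocity of $\partial D_t$, property (P) for $J_k$ reads
$$
\Delta_y\psi_k=-\partial_tJ_k^t-\operatorname{div}_yB_k^y,\qquad \partial_n\psi_k=\beta J_k^t-B_k^y\cdot n .
$$
The compatibility condition is $\frac d{dt}\int_{D_t}J^t_k\,dy=0$, which holds. So all terms can be determined as smooth functions.

*Step 2: the remainder.* Truncating at order five gives an irrotational field $\widetilde V=Z+E$, where $Z$ is admissible and $E=O(\varepsilon^6)$ in every $C^k(\mathcal M)$. The Euclidean $C^3$ norm of $E$ is $O(\varepsilon^5)$, and $|\Omega_\varepsilon|=O(\varepsilon^{-1})$. Solve $\Delta\vartheta=\operatorname{div}E$ with $\partial_n\vartheta=E\cdot n$. Then $\widetilde V-\nabla\vartheta$ is irrotational and admissible, and
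$$
\|\nabla\vartheta\|_{L^2}\le\|E\|_{L^2}\le C\varepsilon^{9/2}.
$$
Pieces of $\Omega_\varepsilon$ of unit length are smoothly close to straight cylinders over the sections $D_t$. Local Schauder estimates thus hold uniformly and give $\|\nabla\vartheta\|_{C^2(\overline{\Omega_\varepsilon})}\le C\varepsilon^{9/2}$. Each $t$-derivative costs a factor $\varepsilon^{-1}$, so $\nabla\vartheta=O(\varepsilon^{5/2})$ in $C^2(\mathcal M)$.

The exact field $V$ therefore satisfies, in $C^2(\mathcal M)$,
$$
V/V^t=J_0+O(\varepsilon),\qquad 1/V^t=1+\varepsilon(2y_1-g_1')+O(\varepsilon^2).
$$
The flow of $V/V^t$ at time $2\pi$ is $F_\varepsilon$, and $\tau_\varepsilon$ is the integral of $1/V^t$ along this flow. Since $\int_0^{2\pi}g_1'=0$, the result follows. ∎

## 5. A hyperbolic model with boundary

### 5.1 The model and the mixing theorem

The matrix $A=\begin{pmatrix}29&12\\12&5\end{pmatrix}$ acts on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. It fixes $q=(1/4,0)$ and each of the four points of $\mathcal C=\frac12\mathbb Z^2/\mathbb Z^2$. We use orthonormal coordinates $(z^1,z^2)$ in which $A=\operatorname{diag}(\Lambda,\Lambda^{-1})$, with $\Lambda=17+12\sqrt2\in(33,34)$. Let $r$ be the distance to $\mathcal C$.

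Replace each point of $\mathcal C$ by a circle, using the coordinates $I=r^2/2\ge0$ and the polar angle $\theta$. Then take the quotient by $z\mapsto-z$. The result is a sphere with four holes, denoted by $S$, with a smooth area form equal to $dI\wedge d\theta$ near the boundary. The matrix $A$ induces an area-preserving diffeomorphism $F_0$ of $S$ which maps each boundary circle to itself. Functions on $S$ are regarded as even functions on $\mathbb T^2\setminus\mathcal C$.

Let $F$ be a smooth diffeomorphism of $S$ which is $C^2$-close to $F_0$, and let $f$ be its lift close to $A$. Near the boundary, $F_0^{-1}F(I,\theta)=(I(1+g_1),\theta+g_2)$ with $g_1,g_2$ smooth and $C^1$-small. Thus $f-A=r\,G(r^2/2,\theta)$ near $\mathcal C$, with $G$ smooth and $C^1$-small. It follows that $f$ extends to a bi-Lipschitz homeomorphism of $\mathbb T^2$ fixing $\mathcal C$, and that
$$
|Df^{\pm1}-A^{\pm1}|\le\eta,\qquad |D^kf^{\pm1}|\le C_kr^{1-k},\qquad |D^kg|\le C_kr^{-k}\quad(g\in C^\infty(S)). \tag{5.1}
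$$
Here $\eta$ is as small as we wish, while the constants $C_k$ depend on $F$ and $g$. In particular, $f^{\pm1}$ is $35$-Lipschitz.

The horizontal cone $|\xi^2|\le|\xi^1|/2$ is invariant under $Df$, which multiplies $\xi^1$ by a number in $[\Lambda-2\eta,35]\subset[32,35]$. The vertical cone behaves in the same way under $Df^{-1}$. Both statements also hold for chords.

On the universal cover, set
$$
\Xi(z)=\lim_{n\to\infty}\Lambda^{-n}\big((f^nz)^1,(f^{-n}z)^2\big).
$$
This is a continuous map close to the identity, with $\Xi\circ f=A\circ\Xi$. If two points have the same value of $\Xi^1$, their forward orbits stay at bounded distance, so their difference lies in the vertical cone. The symmetric statement holds for $\Xi^2$. Hence $\Xi$ is a homeomorphism of $\mathbb T^2$, and the stable and unstable leaves of $f$ are graphs with slope at most $1/2$. The map $\Xi$ fixes $\mathcal C$. We put $q_F=\Xi^{-1}(q)$.

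Let $Df(z)$ map the direction $(1,m)$ to $(1,\Gamma(z,m))$. Define slopes on $\mathbb T^2\setminus\mathcal C$ by $m^+_0=0$ and
$$
m^+_{k+1}\circ f=\Gamma(\cdot,m^+_k),\qquad\text{so that}\qquad (\nabla m^+_{k+1})\circ f=(\partial_z\Gamma+\partial_m\Gamma\,\nabla m^+_k)(Df)^{-1}. \tag{5.2}
$$
Since $|\partial_m\Gamma|\le2^{-9}$, these recursions contract by the factors $2^{-9}$ and $1/14$, respectively. Define the directions $(m^-_k,1)$ in the same way from $f^{-1}$ and the vertical direction.

Let $\tau\in C^\infty(S)$. If $\pi$ is the projection onto $(m^-,1)$ along $(1,m^+)$, define a function $\omega[m^+,m^-]$ by
$$
d(d\tau\circ\pi)=\omega[m^+,m^-]\;dz^1\wedge dz^2 .
$$
It depends only on the 1-jets of $m^\pm$ and the 2-jet of $\tau$. By (5.2), the limit
$$
\omega_*(F,\tau)=\lim_{k\to\infty}\omega[m^+_k,m^-_k](q_F)
$$
exists, with exponential convergence. It is continuous in $(F,\tau)\in C^2\times C^2$, linear in $\tau$, and zero for constant $\tau$. Moreover, $\omega_*(F_0,\tau)=\partial_1\partial_2\tau(q)$.

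**Theorem 5.1.** *There is a $C^2$-neighbourhood $\mathcal U$ of $F_0$ with the following property. Let $F\in\mathcal U$ be smooth and preserve a smooth positive area form $\varpi$. Let $\tau>0$ be smooth, with $\omega_*(F,\tau)\ne0$. Then there are $k,C,\gamma>0$ such that the special flow $\Phi_t$ over $F$ with roof $\tau$ satisfies*
$$
\Big|\int g_1\,(g_2\circ\Phi_t)\;\varpi\otimes dt\Big|\le Ce^{-\gamma t}\|g_1\|_{C^k}\|g_2\|_{C^k}\qquad(t\ge0)
$$
*whenever $g_1$ has zero mean.*

The proof occupies the rest of this section and the next one. It suffices to treat the double cover, that is, the special flow over $f$. We write $\varpi=\varrho\,dz^1\wedge dz^2$, where $\varrho$ is smooth and positive on $S$. Until Section 7, the letters $u,v,w$ denote words and $a$ denotes a prime word, as defined next.

### 5.2 Coding away from the boundary

Fix a Markov partition for $A$ into small rectangles whose sides lie on the stable and unstable lines through $0$ [AW]. The fixed point $q$ is interior to a rectangle $R_0$. Let $\mathcal S$ be the set of rectangles that meet $\mathcal C$, so that $R_0\notin\mathcal S$. Transport the partition by $\Xi^{-1}$. Its boundary is Lipschitz, so almost every point has a unique itinerary $(\xi_k)_{k\in\mathbb Z}$.

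An allowed word $w=(\xi_0,\dots,\xi_n)$ has length $|w|=n$ and determines a closed strip $[w]$ of points with this itinerary. For $A$, the area of this strip is $\asymp\Lambda^{-n}$. For $f$, the expansion of horizontal chords gives
$$
\varpi[w]\le C(\Lambda-2\eta)^{-n}. \tag{5.3}
$$

Fix a large integer $\ell_0$. A *run* is a maximal block of consecutive symbols in $\mathcal S$. A run of $\ell\ge\ell_0$ symbols casts a *shadow*, which consists of the run and the $400\ell$ positions on each side. A *cut* is a position with symbol $R_0$ that lies in no shadow.

A word is *safe* if both its endpoints are cuts, and *prime* if it has no other cut. Safe words concatenate, sharing an endpoint, and factor uniquely into primes. Let $\mathcal A$ be the set of primes, and let $o=(R_0,R_0)\in\mathcal A$. We write $\#w$ for the number of prime factors of $w$. After the next lemma, all words are safe.

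**Lemma 5.2.** *If $\ell_0$ is large and $\eta$ is small, then almost every itinerary has infinitely many cuts in both directions, and $\sum_{a\in\mathcal A}(\Lambda-2\eta)^{-|a|}e^{c|a|}<\infty$ for some $c>0$.*

*Proof.* Let
$$
g=\mathbf 1\{\xi_0=R_0\}-801\,\ell_0\,\mathbf 1\{\xi_0,\dots,\xi_{\ell_0-1}\in\mathcal S\}.
$$
For $A$, Lebesgue measure is a mixing finite Markov chain. The second event has probability exponentially small in $\ell_0$, so $g$ has mean $2c_1>0$ if $\ell_0$ is large. The event $\{S_ng\le c_1n\}$, where $S_n$ is the Birkhoff sum, then has probability at most $Ce^{-c_0n}$. The constant $c_0$ does not depend on $F$. Choose $\eta$ so that $\Lambda/(\Lambda-2\eta)\le e^{c_0/2}$.

A run of $\ell\ge\ell_0$ symbols shadows $801\ell$ positions and contains at least $\ell/\ell_0$ occurrences of the second event. Hence $S_ng\le1$ on a prime of length $n$. There are thus at most $C\Lambda^ne^{-c_0n}$ such primes, which proves the second claim.

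By (5.3), the event $\{S_ng\le c_1n\}$ has $\varpi$-measure at most $Ce^{-c_0n/2}$. By the Borel–Cantelli lemma, $g$ has positive mean on almost every ergodic component of $\varpi$. On such a component, the symbol $R_0$ is more frequent than shadowed positions, so cuts have positive frequency. ∎

Consequently, the first return map to the set of points with a cut at time $0$ is the shift $\sigma$ on $\mathcal A^{\mathbb Z}$. Let $\nu$ be the normalized restriction of $\varpi$. Our flow is isomorphic to the special flow over $(\sigma,\nu)$ whose roof $T$ is the sum of $\tau$ along the prime $a_0$. Note that $T\asymp|a_0|$. We write a sequence as $y.x$, with past $y$ and future $x=(a_0,a_1,\dots)$.

Let $|w|=n$ and $z,z'\in[w]$. Put $z_k=f^kz$, $d_k=\min(k,n-k)$ and $\rho=1.01$. Then
$$
|z_k-z_k'|\le C\,32^{-d_k},\qquad r(z_k)\ge c\,\rho^{-d_k}. \tag{5.4}
$$
The first bound follows from the cone conditions. For the second, suppose that $k$ lies in a run of $\ell$ symbols. The orbit leaves $\mathcal S$ within $\ell$ steps, so $r(z_k)\ge c\,35^{-\ell}$. Either $\ell<\ell_0$ or $d_k\ge400\ell$, and $35^{1/400}<\rho$.

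### 5.3 Distortion estimates

For $z\in[w]$ and $|m|\le1/2$, let $J(z,m)$ be the first component of $Df^n(z)(1,m)$. Put
$$
\omega_k(z)=\varrho(z_k)^{-1}\,\omega[m^+_k,m^-_{n-k}](z_k).
$$
Fix a point $z_w\in[w]$ and define
$$
p(w)=\frac1{J(z_w,0)},\qquad \alpha(w)=\sum_{k<n}\omega_k(z_w),\qquad \mathcal D(w)=p(w)\big(1+|\alpha(w)|\big).
$$
For the empty word, set $p=\mathcal D=1$. We have $35^{-|w|}\le p(w)\le(\Lambda-2\eta)^{-|w|}$.

**Lemma 5.3.** *On $[w]$, one has $J\asymp1/p(w)$ and $\sum_{k<n}\omega_k=\alpha(w)+O(1)$. Moreover,*
$$
p(uw)\asymp p(u)p(w),\qquad \alpha(uw)=\alpha(u)+\alpha(w)+O(1),\qquad \alpha(o^l)=l\,\omega_*/\varrho(q_F)+O(1),
$$
*and*
$$
c\,36^{-|u|}\mathcal D(w)\le\mathcal D(uw),\ \mathcal D(wu)\le C\,16^{-|u|}\mathcal D(w). \tag{5.5}
$$

*Proof.* Run the recursions (5.2) along two orbits in $[w]$, from arbitrary initial data with $|m|\le1/2$ and $\nabla m$ bounded. We use (5.1), (5.4) and $|d_i-d_k|\le|i-k|$.

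The source term in the second recursion is $O(\rho^{d_k})$, so $|\nabla m_k|\le C\rho^{d_k}$. Subtracting the recursions for the two orbits gives
$$
|m_{k+1}-m'_{k+1}|\le2^{-9}|m_k-m_k'|+C\rho^{d_k}32^{-d_k},
$$
so $|m_k-m_k'|\le C16^{-d_k}$. In turn,
$$
|\nabla m_{k+1}-\nabla m'_{k+1}|\le\tfrac1{14}|\nabla m_k-\nabla m_k'|+C\rho^{2d_k}16^{-d_k},
$$
so $|\nabla m_k-\nabla m'_k|\le C8^{-d_k}$. The same estimates hold for $m^-$.

It follows that the logarithms of the $k$th factors of $J$ differ by $O(16^{-d_k})$. Also $|\omega_k|\le C\rho^{2d_k}$ and $|\omega_k-\omega_k'|\le C4^{-d_k}$. Summing over $k$ proves the first assertions and gives $|\alpha(w)|\le C\rho^{|w|}$.

At a cut, $d_k=0$, so $\nabla m^\pm$ is bounded there. The comparison can therefore be applied separately to the factors of $uw$, which gives the two concatenation rules. The formula for $\alpha(o^l)$ follows from the exponential convergence at $q_F$. Finally, (5.5) follows from these rules and $|\alpha(u)|\le C\rho^{|u|}$. ∎

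Let $\varphi=-\log J$ along $a_0$, computed with the limiting slope $\lim_km_k^+$. The proof above, together with (5.4), shows that
$$
|T-T'|+|\varphi-\varphi'|\le C16^{-j} \tag{5.6}
$$
for sequences that agree in the positions $-j,\dots,j$, where $j\ge0$.

We use the following standard facts [MU, AD]. A potential satisfying (5.6) and $\sum_a\sup_{a_0=a}e^\varphi<\infty$ has a finite pressure $P$ and an ergodic Gibbs measure. This measure gives the cylinder of $w$ a mass $\asymp\exp(S_{\#w}\varphi-P\#w)$. The conditional probability $\mathsf p(u|x)$ that the future $x$ is preceded by $u$ is comparable to the mass of $u$, and
$$
|\log\mathsf p(u|x)-\log\mathsf p(u|x')|\le C2^{-\#w}\qquad(x,x'\in\langle w\rangle). \tag{5.7}
$$
Here $\langle w\rangle$ is the set of futures beginning with $w$. The associated transfer operator has a spectral gap on the space $\mathrm{Lip}$ of bounded Lipschitz functions, for the metric $2^{-\#(\text{common prefix})}$.

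**Lemma 5.4.** *The measure $\nu$ is the Gibbs measure of $\varphi$, and $\nu\langle w\rangle\asymp p(w)$.*

*Proof.* By Lemma 5.3, a horizontal line meets $[w]$ in a set of length at most $Cp(w)$. Hence $\varpi[w]\le Cp(w)$ and $\nu\langle w\rangle\le Cp(w)$.

A fixed unstable fibre of $R_0$ meets $[w]$ in an arc which $f^{|w|}$ maps onto a full fibre. This arc has length at least $cp(w)$. For words of equal length, these arcs have disjoint interiors, so $\sum_{|w|=n}p(w)\le C$. Thus $\varphi-\epsilon|a_0|$ has nonpositive pressure for every $\epsilon>0$. By Lemma 5.2 the pressure is continuous at $\epsilon=0$, so $P\le0$.

Therefore $\nu$ is absolutely continuous with respect to the Gibbs measure. It is invariant, so the two coincide by ergodicity. The bound $\nu\langle w\rangle\le Cp(w)$ then forces $P=0$. ∎

### 5.4 The temporal distance

For pasts $y_0,y_1$ and futures $x_0,x_1$, let $z^{ij}$ be the point coded by $y_i.x_j$. Define
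$$
\Delta(y_0,y_1;x_0,x_1)=\sum_{k\in\mathbb Z}\ \sum_{i,j\in\{0,1\}}(-1)^{i+j}\,\tau(f^kz^{ij}).
$$
The series converges and is uniformly bounded, by (5.4). The same value is obtained by summing $T$ along the orbits of $\sigma$.

**Lemma 5.5.** *There is $C_1$ such that $|\Delta|\le C_1\mathcal D(w)$ whenever $x_0,x_1\in\langle w\rangle$. There are also words $u_0,u_1$ with $\#u_0=\#u_1$, a finite set of words $\mathcal V$ and $c>0$ with the following property. For every nonempty $w$ one can find $v_0,v_1\in\mathcal V$ such that*
$$
|\Delta(o^\infty u_0,o^\infty u_1;x_0,x_1)|\ge c\,\mathcal D(w)\qquad\text{for all }x_0\in\langle wv_0\rangle,\ x_1\in\langle wv_1\rangle. \tag{5.8}
$$

*Proof.* Let $|w|=n\ge1$ and $x_0,x_1\in\langle w\rangle$. Let $R\subset[w]$ be the quadrilateral with corners $z^{ij}$, bounded by stable and unstable arcs. We claim that
$$
|\Delta|=|\alpha(w)|\,\varpi(R)+O(p(w)). \tag{5.9}
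$$

By Lemma 5.3, the unstable sides of $R$ have length $O(p(w))$. Since $\det Df^n\asymp1$ and the two cones are transverse, $Df^n$ contracts the stable sides by a factor $\asymp p(w)$. For $k<0$, pair the corners with the same past. For $k\ge n$, pair those with the same future. By (5.1) and (5.4), these terms contribute $O(p(w))$ to $\Delta$.

Up to sign, the remaining terms equal the integral of $d\tau_n$ over the two stable sides of $\partial R$, where $\tau_n=\sum_{k<n}\tau\circ f^k$. Let $\pi$ be the projection onto $(m_n^-,1)$ along $(1,0)$, and set $\beta=d\tau_n\circ\pi$.

Let $\xi$ be a unit tangent vector to a stable side. Then $Df^n(\xi-\pi\xi)=O(p(w))$, so $|Df^k(\xi-\pi\xi)|\le Cp(w)32^{k-n}$. As $|\nabla\tau(z_k)|\le C\rho^{n-k}$, we get $d\tau_n(\xi)=\beta(\xi)+O(p(w))$. For a unit tangent vector to an unstable side, $|\beta(\xi)|\le C\sum_k(\rho/32)^k\le C$. Hence
$$
\pm\Delta=\oint_{\partial R}\beta+O(p(w)).
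$$
The map $Df^k$ carries $\pi$ to the projection onto $(m^-_{n-k},1)$ along $(1,m^+_k)$, and $f$ preserves $\varpi$. Thus $d\beta=\big(\sum_{k<n}\omega_k\big)\varpi$. Now Green's formula, Lemma 5.3 and $\varpi(R)\le Cp(w)$ give (5.9), and with it the upper bound.

The set of points with a cut at time $0$ has positive area. It therefore meets three distinct stable fibres of $R_0$ and three distinct unstable ones. Taking long cylinders around these fibres, we find words $v_0^*,v^*,v_1^*$ whose strips are disjoint and lie in this order. We also find words $u_0,u^*,u_1$, with equally many primes, having the same property as ends of pasts.

If $y_i$ ends with $u_i$ and $x_j\in\langle wv^*_j\rangle$, then $R$ contains the cylinder of $u^*wv^*$. By Lemma 5.4, $\varpi(R)\ge cp(w)$. So (5.9) gives $|\Delta|\ge c\,\mathcal D(w)$, provided that $|\alpha(w)|$ exceeds a fixed constant.

Since $\omega_*\ne0$, Lemma 5.3 provides a fixed $l_0$ such that $|\alpha(wo^l)|$ exceeds this constant for $l=0$ or for $l=l_0$. Apply the preceding estimate to $wo^l$ and use (5.5). This proves (5.8) with $v_j=o^lv_j^*$. ∎

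## 6. Exponential decay of correlations

### 6.1 Twisted transfer operators

We first remove the dependence of the roof on the past, as in Sinai's lemma. Let $T_o$ be the value of $T$ at the constant sequence $o$, and put
$$
\chi(y.x)=\sum_{j\ge0}\big[T\sigma^j(y.x)-T\sigma^j(o^\infty.x)\big]-\sum_{j<0}\big[T\sigma^j(o^\infty.x)-T_o\big].
$$
By (5.6), $\chi$ is bounded and oscillates by $O(2^{-j})$ when the positions $-j,\dots,j$ are fixed. The function $\overline T=T-\chi+\chi\circ\sigma$ depends only on the future. For $\#u=m$, its Birkhoff sum is
$$
\overline T_m(ux)=mT_o+\sum_{j\in\mathbb Z}\big[T\sigma^j(o^\infty u.x)-T\sigma^j(o^\infty.x)\big].
$$
Therefore
$$
\overline T_m(ux)-\overline T_m(ux')=\Delta(o^\infty u,o^\infty;x,x'). \tag{6.1}
$$

Define $\mathcal L_s$ by
$$
\mathcal L_s^m\phi(x)=\sum_{\#u=m}\mathsf p(u|x)\,e^{-s\overline T_m(ux)}\phi(ux),\qquad \mathcal L=\mathcal L_0 .
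$$
By Lemmas 5.2 and 5.4, $\mathcal L_s$ is an analytic family of operators on $\mathrm{Lip}$ for small $|\operatorname{Re}s|$. By (5.7), (6.1) and Lemma 5.5,
$$
\begin{aligned}
\|\mathcal L^m_s\phi\|_\infty&\le Ce^{C|\operatorname{Re}s|m}\|\phi\|_\infty,\\
|\mathcal L_s^m\phi|_{\rm Lip}&\le Ce^{C|\operatorname{Re}s|m}\big((1+|s|)\|\phi\|_\infty+2^{-m}|\phi|_{\rm Lip}\big).
\end{aligned} \tag{6.2}
$$

The next lemma is the core of the proof.

**Lemma 6.1.** *There are $N,C,c>0$ such that, for all large $b$, all $n\ge\log b$ and every $\phi$ with $|\phi|\le1$ that depends only on the first $m$ primes,*
$$
\|\mathcal L_{ib}^{m+Nn}\phi\|_{L^2(\nu)}\le Ce^{-cn}.
$$

*Proof.* Let $\zeta>0$ be a small constant, fixed at the end, and let $N=\lceil2\log_2(1/\zeta)\rceil$. Constants denoted by $C$, $c$ or $L$ in Steps 1–4 do not depend on $\zeta$, except in the final estimate.

*Step 1: cells.* Put $\mathcal D_b=bC_1\mathcal D$. The *cell* of a future $x$ is its shortest prefix $w$ with $\mathcal D_b(w)\le1$. The cells define a partition of the futures. We call a cell *good* if $\mathcal D_b(w)\ge\zeta$. We need the following property.

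(∗) If $w$ is a cell and $\#u=N$, then $\langle uw\rangle$ lies in a single cell $w_1$. If $w_1$ is good and $v\in\mathcal V$, then $\langle uw\rangle$ is either contained in $\langle w_1v\rangle$ or disjoint from it.

Indeed, $\mathcal D_b(uw)\le C16^{-N}\le1$ by (5.5), which gives the first claim. If $uw$ were a prefix of $w_1v$, we would have $c\zeta\le\mathcal D_b(w_1v)\le C16^{-N}$. This is false for small $\zeta$, which gives the second claim.

*Step 2: domination.* Let $\phi_k=\mathcal L_{ib}^{m+Nk}\phi$, $U_i=o^{N-\#u_i}u_i$ and $\gamma(w)=\mathcal D_b(w)+2^{-\#w}$. We construct inductively
$$
H_0=1,\qquad H_{k+1}=\mathcal L^N\big((1-\delta\mathbf 1_{E_k})H_k\big),
$$
where $0<\delta\le1/2$ depends only on $\zeta$. The set $E_k$ is a union of sets $\langle U_iwv\rangle$, one for each good cell $w$, with $i\in\{0,1\}$ and $v\in\mathcal V$ depending on $k$ and $w$. The induction hypothesis is
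$$
|\phi_k|\le H_k,\qquad |\phi_k(x)-\phi_k(x')|\le L\gamma(w)H_k(x), \tag{6.3}
$$
where the second inequality is required whenever $x,x'\in\langle w\rangle$ and $w$ begins with a cell. For $k=0$ and $L$ large, (6.3) follows from (5.7), (6.1) and Lemma 5.5.

Write $H_k$ as a sum over words with $Nk$ primes. By (∗), applied repeatedly, all the indicator factors in this sum are constant on $\langle uw\rangle$, for any cell $w$ and $\#u=N$. By (5.7), $H_k$ therefore varies by a factor at most $1+C2^{-N}$ on $\langle uw\rangle$. Since $\gamma(uw)\le C2^{-N}\gamma(w)$, we obtain
$$
|\phi_{k+1}(x)-\phi_{k+1}(x')|\le(C+CL2^{-N})\gamma(w)\,\mathcal L^NH_k(x)\le L\gamma(w)H_{k+1}(x)
$$
for $L=4C$ and $\zeta$ small, whatever the choice of $E_k$.

It remains to choose $E_k$ so that $|\phi_{k+1}|\le H_{k+1}$. On a good cell $w$, consider
$$
Z_i(x)=\mathsf p(U_i|x)\,e^{-ib\overline T_N(U_ix)}\phi_k(U_ix),\qquad B_i(x)=\mathsf p(U_i|x)\,H_k(U_ix).
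$$
It suffices to find $i$ and $v\in\mathcal V$ such that
$$
|Z_0+Z_1|\le B_0+B_1-\delta B_i\quad\text{on }\langle wv\rangle. \tag{6.4}
$$
By (6.3), $\phi_k$ varies by at most $C2^{-N}H_k$ on $\langle U_iw\rangle$. If $|Z_i|\le B_i/2$ at one point of the cell, then $|Z_i|\le3B_i/4$ on the whole cell, and (6.4) holds.

Otherwise, the argument of $\phi_k$ varies by $O(2^{-N})$ on each $\langle U_iw\rangle$. Let $\vartheta=\arg(Z_0/Z_1)$ and take $v_0,v_1$ from Lemma 5.5. For $x_j\in\langle wv_j\rangle$, formula (6.1) gives, modulo $2\pi$,
$$
\vartheta(x_0)-\vartheta(x_1)=-b\,\Delta(o^\infty u_0,o^\infty u_1;x_0,x_1)+O(2^{-N}).
$$
Here $c\zeta\le b|\Delta|\le1$, while $2^{-N}\le\zeta^2$. So on one of the two sets $\langle wv_j\rangle$, the angle $\vartheta$ stays at distance at least $c\zeta$ from $2\pi\mathbb Z$. On that set,
$$
|Z_0+Z_1|\le B_0+B_1-c\zeta^2\min(B_0,B_1).
$$
The ratio $B_0/B_1$ varies by a bounded factor over the cell. Hence (6.4) holds for one value of $i$, with $\delta=c\zeta^2$.

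*Step 3: the gain on good cells.* Let $G_k$ be the union of the sets $\langle wv\rangle$ just chosen, and let $\mathcal G$ be the union of the good cells. By the Cauchy–Schwarz inequality,
$$
H_{k+1}^2\le(1-\delta_1\mathbf 1_{G_k})\,\mathcal L^N(H_k^2),
$$
with $\delta_1=\delta\inf_{i,x}\mathsf p(U_i|x)>0$. Thus $\int H_n^2\,d\nu\le\int\Pi\,d\nu$, where
$$
\Pi=\prod_{k=1}^n(1-\delta_1\mathbf 1_{G_{k-1}})\circ\sigma^{Nk}.
$$

Define $K_0=1$ and $K_{k+1}=(1-\delta_1\mathbf 1_{G_k})(1+\delta_2\mathbf 1_{\mathcal G})\,\mathcal L^NK_k$. By (∗) and (5.7), $\mathcal L^NK_k$ varies by a bounded factor on each cell. Also $\nu\langle wv\rangle\ge c\,\nu\langle w\rangle$ for $v\in\mathcal V$. Taking $\delta_2=c\delta_1$, we get $\int K_{k+1}\le\int K_k\le1$. In other words,
$$
\int\Pi\,(1+\delta_2)^{n-\mathsf b}\,d\nu\le1,
$$
where $\mathsf b(x)$ is the number of $k\in[1,n]$ with $\sigma^{Nk}x\notin\mathcal G$. Consequently,
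$$
\int H_n^2\,d\nu\le(1+\delta_2)^{-n/2}+\nu\{\mathsf b\ge n/2\}. \tag{6.5}
$$

*Step 4: bad times are rare.* Let $a_{j(k)}$ be the last prime of the cell of $\sigma^{Nk}x$. By (5.5), $j(k)\le Nk+C\log b\le(N+C)n$. If this cell is not good, then $\mathcal D_b$ falls from above $1$ to below $\zeta$ when the last prime is added. By (5.5), this forces $|a_{j(k)}|\ge c\log(1/\zeta)$.

Suppose that $j(k)=j(k')=j$ with $k<k'$. The cell at time $k$ without its last prime has $\mathcal D_b>1$, while the cell at time $k'$ has $\mathcal D_b\le1$. By (5.5), $1\le C16^{-N(k'-k)}36^{|a_j|}$. So at most $C|a_j|$ values of $k$ have $j(k)=j$. It follows that $\mathsf b\le C\Sigma$, where
$$
\Sigma=\sum_{j\le(N+C)n}|a_j|\,\mathbf 1\{|a_j|\ge c\log(1/\zeta)\}.
$$
Since $\mathsf p(a|x)\le Cp(a)$, Lemma 5.2 provides a fixed $t>0$ such that
$$
\int e^{t\Sigma}\,d\nu\le(1+C\zeta^{c})^{(N+C)n+1}.
$$
Now $N\zeta^c\to0$ as $\zeta\to0$. For small $\zeta$, Chebyshev's inequality gives $\nu\{\mathsf b\ge n/2\}\le Ce^{-cn}$. Together with (6.3) and (6.5), this proves the lemma. ∎

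**Proposition 6.2.** *In some strip $|\operatorname{Re}s|<s_0$, the operator $(1-\mathcal L_s)^{-1}$ on $\mathrm{Lip}$ is analytic except for a simple pole at $0$. Its norm is at most $C|s|^C$ for $|\operatorname{Im}s|\ge1$.*

*Proof.* By complex conjugation we may assume $b=\operatorname{Im}s\ge0$. For large $b$, use the norm $\|\phi\|_b=\|\phi\|_\infty+|\phi|_{\rm Lip}/b$. A function with $\|\phi\|_b\le1$ is within $b2^{-m}$ of a function of the first $m$ primes. So Lemma 6.1 gives $\|\mathcal L_{ib}^{n_1}\phi\|_{L^2}\le Cb^{-c}$ for some $n_1=O(\log b)$.

Next use $|\mathcal L_{ib}^k\psi|\le\mathcal L^k|\psi|$ and the spectral gap of $\mathcal L$. After $O(\log b)$ further steps, this yields a bound $Cb^{-c}$ in $L^\infty$. After $O(\log b)$ more, (6.2) yields such a bound in $\|\cdot\|_b$. Thus, with $n=\lceil C\log b\rceil$,
$$
\|\mathcal L^n_{ib'}\|_b\le b^{-c}\qquad(|b'-b|\le1).
$$
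On a small fixed disc centred at $ib$, (6.2) gives $\|\mathcal L_s^n\|_b\le b^C$. Since $\log\|\mathcal L_s^n\|_b$ is subharmonic, the two-constants theorem gives $\|\mathcal L_s^n\|_b\le1/2$ for $s=ib+s'$, $s'\in[-s_0,s_0]$, with $s_0$ independent of $b$. This proves the claim for large $b$.

For every $b$, (6.2) makes $\mathcal L_{ib}$ quasi-compact with spectral radius at most $1$. If $1$ is an eigenvalue, then $e^{-ib\overline T}\phi=\phi\circ\sigma$ for some Lipschitz $\phi$ with $|\phi|=1$ [AD]. Insert this in (6.1) for the words $o^lu_0$ and $o^lu_1$, and let $l\to\infty$. We obtain
$$
b\,\Delta(o^\infty u_0,o^\infty u_1;x_0,x_1)\in2\pi\mathbb Z\qquad\text{for all }x_0,x_1 .
$$
By Lemma 5.5, $\Delta$ takes arbitrarily small nonzero values here. Hence $b=0$.

Finally, near $s=0$ the leading eigenvalue is simple and equals $1-s\int T\,d\nu+O(s^2)$. The result follows by compactness, after decreasing $s_0$. ∎

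### 6.2 Proof of Theorem 5.1

We use the Laplace transform, following Pollicott [Po]. Let $\mathcal K(t)$ be the correlation in the statement, and assume $\|g_1\|_{C^1},\|g_2\|_{C^1}\le1$. For a sequence coding the point $z$, put
$$
P=e^{-s\chi}\int_0^Te^{st}g_1(\Phi_tz)\,dt,\qquad Q=e^{s\chi}\int_0^Te^{-st}g_2(\Phi_tz)\,dt .
$$
For small $\operatorname{Re}s>0$, and up to a normalizing factor,
$$
\widehat{\mathcal K}(s)=\mathcal K_0(s)+\sum_{n\ge1}\int e^{-s\overline T_n}\,P\;(Q\circ\sigma^n)\,d\nu .
$$
The term $\mathcal K_0$ accounts for pairs of times within the same prime. It is analytic and bounded in a strip, by Lemma 5.2.

Fix a small $\epsilon>0$, and let $|\operatorname{Re}s|$ be much smaller than $\epsilon$. Then $|P|,|Q|\le Ce^{\epsilon|a_0|}$. Suppose that two sequences agree in the positions $-j,\dots,j$. By (5.4), the corresponding flow orbits stay $O(16^{-j})$-close, in a smooth metric, during the time $T$. So $P$ and $Q$ oscillate by at most $C(1+|s|)e^{\epsilon|a_0|}2^{-j}$ on such pairs.

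By (5.7), the conditional expectation $\overline P$ of $P$ given the future obeys the same bounds. Hence $\|\mathcal L_s\overline P\|_{\rm Lip}\le C(1+|s|)$.

By replacing the distant past with $o^\infty$ and telescoping, write $Q=\sum_{l\ge0}Q_l$. Here $Q_l$ depends only on the positions $\ge-l$, and $|Q_l|\le C(1+|s|)2^{-l}e^{\epsilon|a_0|}$. Then
$$
\sum_{n>l}\int e^{-s\overline T_n}P\,(Q_l\circ\sigma^n)\,d\nu=\int\big[(1-\mathcal L_s)^{-1}\mathcal L_s\overline P\big]\,e^{-s\overline T_l}\,(Q_l\circ\sigma^l)\,d\nu .
$$
The terms with $n\le l$ are analytic, and their sum is at most $C(1+|s|)\,l\,e^{C|\operatorname{Re}s|l}2^{-l}$. Since $\int e^{|\operatorname{Re}s|\,|\overline T_l|+\epsilon|a_l|}d\nu\le Ce^{C|\operatorname{Re}s|l}$, everything can be summed over $l$ in a narrow strip.

By Proposition 6.2, $\widehat{\mathcal K}$ extends to $\operatorname{Re}s>-2\gamma$ for some $\gamma\in(0,1/2)$, with at most a simple pole at $0$. The flow is ergodic because $\nu$ is, and $g_1$ has zero mean. So the residue vanishes, and
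$$
|\widehat{\mathcal K}(s)|\le C(1+|s|)^{k_0}\|g_1\|_{C^1}\|g_2\|_{C^1}\qquad(\operatorname{Re}s\ge-\gamma)
$$
for some integer $k_0$.

Let $X$ be the generator of the flow and $k_1=k_0+2$. Subtract from $\mathcal K$ the function $e^{-t}\times(\text{polynomial of degree}<k_1)$ which has the same derivatives of order $<k_1$ at $t=0$. The Laplace transform of the difference is $(s+1)^{-k_1}$ times that of the correlation of $g_1$ and $(X+1)^{k_1}g_2$. It is integrable on vertical lines. Moving the inversion contour to $\operatorname{Re}s=-\gamma$ proves the theorem with $k=k_1+1$. ∎

## 7. Proofs of the main results

*Proof of Theorem 2.1.* By Moser's theorem for manifolds with boundary [Ba], we can identify $S$ with the closure of a planar domain $D$ through an area-preserving diffeomorphism. The coordinate $y_1$ then becomes a function on $S$.

We may assume that $\omega_*(F_0,y_1)=\partial_1\partial_2y_1(q)\ne0$. Otherwise, compose the identification with the time-one map of a Hamiltonian supported near $q$ and equal there to $c_1(z^1)^2z^2+c_2z^1(z^2)^2$, in coordinates centred at $q$. This changes $\partial_1\partial_2y_1(q)$ by $dy_1(q)(-2c_2,2c_1)$, which can be made nonzero.

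By Theorem 3.1, there is a closed stirring whose holonomy $F$ lies in $\mathcal U$ and satisfies $\omega_*(F,y_1)\ne0$. Reparametrize it so that all the motion occurs during $[2\pi-\delta,2\pi]$. This does not change $F$, and $\int_0^{2\pi}y_1\circ X_t\,dt\to2\pi y_1$ in $C^2$ as $\delta\to0$. Fix $\delta$ so that $\omega_*\big(F,\int_0^{2\pi}y_1\circ X_t\,dt\big)\ne0$.

Now apply Proposition 4.1. For small $\varepsilon$ we have $F_\varepsilon\in\mathcal U$ and
$$
\omega_*(F_\varepsilon,\tau_\varepsilon)=\varepsilon\,\omega_*\big(F_\varepsilon,(\tau_\varepsilon-2\pi)/\varepsilon\big)\ne0 .
$$
Fix such an $\varepsilon$, and let $\Omega=\Omega_\varepsilon$ and $v$ be the corresponding domain and field. The map $F_\varepsilon$ preserves the flux form $\varpi$ of $v$. The flow of $v$ with Lebesgue measure is smoothly isomorphic to the special flow of Theorem 5.1.

This gives (2.1) with $C^k$ norms. By extension and mollification, a function of unit $H^1$ norm is within $C\ell$ in $L^2$ of a function with the same mean and with $C^k$ norm at most $C\ell^{-k-2}$. Choosing $\ell=e^{-ct}$ gives (2.1) with a smaller $\gamma$.

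The conditions $F\in\mathcal U$ and $\omega_*\ne0$ are $C^2$-open. The argument therefore applies to every smooth field that is tangent to $\partial\Omega$, is $C^2$-close to $v$, and preserves some smooth volume form. This proves assertion 1.

For assertion 2, let $\mathcal B$ be the Biot–Savart operator of $\Omega$ followed by the Leray projection. It maps divergence-free tangent fields of class $C^{j,1/2}$ boundedly to such fields of class $C^{j+1,1/2}$, and $\operatorname{curl}\mathcal B=\mathrm{Id}$ on them [CDG]. For small $\lambda$, the field $v_\lambda=(1-\lambda\mathcal B)^{-1}v$ is $C^2$-close to $v$. It satisfies $\operatorname{curl}v_\lambda=\lambda v_\lambda$ and is smooth by bootstrapping.

For assertion 3, let $\Omega'=\Theta(\Omega)$ with $\Theta$ smooth and $C^4$-close to the identity. Take the irrotational admissible field on $\Omega'$ with the same circulations as $v$. Its pull-back is the gradient of the solution of a Neumann problem for a metric that is $C^3$-close to the Euclidean one. By Schauder estimates, it is $C^2$-close to $v$. It also preserves a smooth volume form, so the argument above applies. ∎

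*Proof of Theorem 2.2.* That exponential mixing gives a squared logarithm is due to [CDE, FI]. We include a short proof in the presence of a boundary.

Let $\kappa=1/a$, and let $\mathcal H=v\cdot\nabla-\kappa\Delta$, with Neumann conditions, act on complex functions of zero mean. This operator is m-accretive, and $\phi_a(t)=e^{-at\mathcal H}f$. By Wei's theorem [We, Theorem 1.3],
$$
\|e^{-t\mathcal H}\|\le e^{\pi/2-t\Psi},\qquad \Psi=\inf\{\|(\mathcal H-i\lambda)g\|_{L^2}:\ \lambda\in\mathbb R,\ \|g\|_{L^2}=1\}.
$$

Let $\|g\|_{L^2}=1$ and $\delta=\|(\mathcal H-i\lambda)g\|_{L^2}\le1$. Taking the real part of the product with $g$ gives $\kappa\|\nabla g\|_{L^2}^2\le\delta$. Consider the unitary group $U_tg=e^{-i\lambda t}g\circ\Phi_t$. For $0\le t\le1$,
$$
\Big|\frac d{dt}\langle U_tg,g\rangle\Big|=\big|\langle(\mathcal H-i\lambda)g,U_{-t}g\rangle-\kappa\langle\nabla g,\nabla U_{-t}g\rangle\big|\le C\delta .
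$$
Hence $\|U_1g-g\|_{L^2}\le C\sqrt\delta$, and so $\|U_ng-g\|_{L^2}\le Cn\sqrt\delta$.

On the other hand, (2.1) gives $|\langle U_ng,g\rangle|\le Cae^{-\gamma n}\le1/2$ for $n=\lceil C\log a\rceil$. Therefore $n\sqrt\delta\ge c$, which means that $\Psi\ge c/\log^2a$. This proves Theorem 2.2, and with it Corollary 1.2. ∎

## References

[AD] J. Aaronson, M. Denker, Local limit theorems for partial sums of stationary sequences generated by Gibbs–Markov maps, *Stoch. Dyn.* 1 (2001).

[AL] E. Andersén, L. Lempert, On the group of holomorphic automorphisms of $\mathbb C^n$, *Invent. Math.* 110 (1992).

[AP] A. Arroyo, E. R. Pujals, $C^k$-robust transitivity for surfaces with boundary, arXiv:0904.2561.

[Ar] V. I. Arnold, Sur la topologie des écoulements stationnaires des fluides parfaits, *C. R. Acad. Sci. Paris* 261 (1965).

[AW] R. L. Adler, B. Weiss, Similarity of automorphisms of the torus, *Mem. Amer. Math. Soc.* 98 (1970).

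[Ba] A. Banyaga, Formes-volume sur les variétés à bord, *Enseign. Math.* 20 (1974).

[BBP] J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Almost-sure exponential mixing of passive scalars by the stochastic Navier–Stokes equations, *Ann. Probab.* 50 (2022).

[BFP] P. Berger, A. Florio, D. Peralta-Salas, Steady Euler flows on $\mathbb R^3$ with wild and universal dynamics, arXiv:2202.02848.

[Bo] P. Boyland, Dynamics of two-dimensional time-periodic Euler fluid flows, arXiv:math/0310058.

[CDE] M. Coti Zelati, M. G. Delgadino, T. M. Elgindi, On the relation between enhanced dissipation timescales and mixing rates, *Comm. Pure Appl. Math.* 73 (2020).

[CDG] J. Cantarella, D. DeTurck, H. Gluck, The Biot–Savart operator for application to knot theory, fluid dynamics, and plasma physics, *J. Math. Phys.* 42 (2001).

[CKRZ] P. Constantin, A. Kiselev, L. Ryzhik, A. Zlatoš, Diffusion and mixing in fluid flow, *Ann. of Math.* 168 (2008).

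[CR] W. Cooperman, K. Rowan, Exponential scalar mixing for the 2D Navier–Stokes equations with degenerate stochastic forcing, preprint (2024).

[Do] D. Dolgopyat, On decay of correlations in Anosov flows, *Ann. of Math.* 147 (1998).

[EG] J. Etnyre, R. Ghrist, Contact topology and hydrodynamics I, *Nonlinearity* 13 (2000).

[ELM] T. M. Elgindi, K. Liss, J. C. Mattingly, Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\mathbb T^2$, *Duke Math. J.* 174 (2025).

[EP] A. Enciso, D. Peralta-Salas, Existence of knotted vortex tubes in steady Euler flows, *Acta Math.* 214 (2015).

[FH] P. Foulon, B. Hasselblatt, Zygmund strong foliations, *Israel J. Math.* 138 (2003).

[FI] Y. Feng, G. Iyer, Dissipation enhancement by mixing, *Nonlinearity* 32 (2019).

[GH] O. Glass, T. Horsin, Approximate Lagrangian controllability for the 2-D Euler equation, *J. Math. Pures Appl.* 93 (2010).

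[JZ] N. Jiang, W. Zhang, A smooth autonomous flow with exponential mixing on the three-torus, arXiv:2610.15717.

[KNRT] K. Koike, V. Nersesyan, M. Rissel, M. Tucsnak, Relaxation enhancement by controlling incompressible fluid flows, arXiv:2506.22233.

[Li] C. Liverani, On contact Anosov flows, *Ann. of Math.* 159 (2004).

[MD] C. J. Miles, C. R. Doering, Diffusion-limited mixing by incompressible flows, *Nonlinearity* 31 (2018).

[MU] R. D. Mauldin, M. Urbański, Gibbs states on the symbolic space over an infinite alphabet, *Israel J. Math.* 125 (2001).

[Po] M. Pollicott, On the rate of mixing of Axiom A flows, *Invent. Math.* 81 (1985).

[Sm] S. Smale, Diffeomorphisms of the 2-sphere, *Proc. Amer. Math. Soc.* 10 (1959).

[Ts] M. Tsujii, Exponential mixing for generic volume-preserving Anosov flows in dimension three, *J. Math. Soc. Japan* 70 (2018).

[TZ] M. Tsujii, Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, *Ann. of Math.* 197 (2023).

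[We] D. Wei, Diffusion and mixing in fluid flow via the resolvent estimate, *Sci. China Math.* 64 (2021).

[Yo] L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, *Ann. of Math.* 147 (1998).
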